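\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Jcal{\mathcal{J}}
\newcommand\Tbb{\mathbb{T}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\p{\mathbb{P}}
\newcommand\q{\mathbb{Q}}
\newcommand\cat{{}^\frown}
\newcommand\res{\restriction}
\newcommand\dom{\operatorname{dom}}
\renewcommand\emptyset{\varnothing}

\begin{document}

\title[The virtual five element basis]{A short proof of the virtual \\ five element basis theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krueger and Moore showed that, given an Aronszajn line $A$ and a Countryman line $C$,
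some proper forcing embeds $C$ or $C^*$ into $A$.
We give a short proof of this theorem.
The main step is one forcing with finite conditions, defined from a maximal ideal,
whose properness is proved directly in \textsf{ZFC}.
A variant of the forcing shows that the consistency of a five element basis
for the uncountable linear orders requires no large cardinals.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{countryman}, Shelah constructed a \emph{Countryman line}: an uncountable linear order $C$
whose square, ordered coordinatewise, can be covered by countably many chains.
Every Countryman line is \emph{Aronszajn}, that is, it is uncountable and contains no copy of
$\omega_1$, of its converse $\omega_1^*$, or of an uncountable set of reals.
\emph{Shelah's conjecture} is the statement that every Aronszajn line contains a Countryman line.
Abraham and Shelah \cite{AS} reduced its consistency to a coloring problem for Aronszajn trees,
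which was solved by Moore.
Together with Baumgartner's theorem on sets of reals \cite{reals}, this gave:

\begin{thm}[\cite{basis}] \label{moore}
Under \textsf{PFA}, the uncountable linear orders have a five element basis:
for every $X \subseteq \Rbb$ of size $\omega_1$ and every Countryman line $C$,
one of $X$, $\omega_1$, $\omega_1^*$, $C$, $C^*$ embeds into any given uncountable linear order.
\end{thm}

To prove that his forcing is proper, Moore used both the bounded forcing axiom \textsf{BPFA} and
the Mapping Reflection Principle.
K\"onig, Larson, Moore, and Veli\v{c}kovi\'c \cite{KLMV} replaced the latter by a saturation
principle $\varphi$, and Veli\v{c}kovi\'c and Venturi \cite{VV} simplified the resulting argument.
Krueger and Moore then showed that a single instance can be forced over any model of \textsf{ZFC}.

\begin{thm}[{\cite[Theorem 1.4]{KM}}] \label{main}
Let $A$ be an Aronszajn line and let $C$ be a Countryman line.
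Then some proper forcing adds an embedding of $C$ or of $C^*$ into $A$.
\end{thm}

Their proof prepares a model in which Moore's analysis can be carried out.
It uses a preservation theorem for subtrees under countable support iterations,
forcings which add reflecting sequences, and a long iteration of lottery sums which stabilizes
certain families of subtrees. It then appeals to the main lemmas of \cite{basis} and \cite{KLMV}.

The purpose of this article is to give a proof which needs none of these tools.
It also makes no use of coherent trees or club isomorphisms.
We derive Theorem \ref{main} from the following analogue for trees of the partition theorem of
Abraham, Rubin, and Shelah \cite{ARS}; open graphs are defined at the end of the introduction.

\begin{thm} \label{clique}
Let $G_0$ and $G_1$ be disjoint open graphs on an $\omega_1$-tree $T$, and suppose that $T$ is
a union of countably many $(G_0 \cup G_1)$-cliques.
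Then for some $i < 2$, a proper forcing adds an uncountable $G_i$-clique.
\end{thm}

Sections \ref{ideal section}--\ref{forcing section} prove Theorem \ref{clique} from first principles.
Theorem \ref{main} follows in Section \ref{main section} by composing with two standard c.c.c.\ forcings.

Our forcing has the same shape as Moore's, and is closest to the version in \cite[Section 3]{VV}.
A condition is a finite piece of a subtree, with models as side conditions in the manner of
Todor\v{c}evi\'c \cite{note}, and each level is required to be positive for the corresponding model.
The difficulty is to keep the levels positive when two conditions are amalgamated.
The new ingredient is the definition of positivity.
We take it from an ideal which is maximal subject to a condition of finite character.
Maximality yields Lemma \ref{product}, which does the work of the c.c.c.\ arguments carried out
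under forcing axioms in \cite{basis} and \cite[Section 2]{VV}.

Since no forcing axiom is needed to prove properness, the forcing can be used over models of \textsf{CH}.
This leads to a further result, proved in Section \ref{strength section} and not needed for
Theorem \ref{main}.
It answers a question from \cite{basis}; see \cite[Questions 13.1 and 13.2]{KM}.
The upper bound obtained in \cite{KM} was an inaccessible cardinal.

\begin{thm} \label{consistency}
If \textsf{ZFC} is consistent, then so is \textsf{ZFC} together with the conclusion of
Theorem \ref{moore} and the existence of a Kurepa tree.
\end{thm}

\bigskip

\emph{Terminology and notation:}
By an $\omega_1$-tree we mean a tree of height $\omega_1$, possibly with several roots, all of whose
levels are countable.
If $s \le t$ and $s$ has height $\gamma$, we write $s = t \res \gamma$ and call $s$ a
\emph{restriction} of $t$ and $t$ an \emph{extension} of $s$.
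The levelwise product of trees is denoted by $\otimes$.
A \emph{graph} is a symmetric irreflexive relation, and a \emph{clique} is a set whose distinct
elements are related.
A graph $G$ on a tree is \emph{open} if whenever $s \mathrel{G} t$,
\begin{itemize}
\item $s' \mathrel{G} t'$ for all $s' \ge s$ and $t' \ge t$, and
\item $(s \res \gamma) \mathrel{G} (t \res \gamma)$ for some non-limit ordinal $\gamma$ which is
at most the heights of $s$ and $t$.
\end{itemize}
Note that every clique of an open graph is an antichain.
Throughout, $\lambda$ is a sufficiently large regular cardinal.

\section{Covers and the Ideal \texorpdfstring{$\Jcal$}{J}} \label{ideal section}

In this section, we define the ideal on which the forcing is based.
Until the end of Section \ref{forcing section}, fix $T$, $G_0$, and $G_1$ as in Theorem \ref{clique},
with $T \in H(\omega_2)$.
As the color of the clique is not known in advance, we carry it along as a label.
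A \emph{labeled node} is an element of $T \times 2$, which we order as two disjoint copies of $T$.

A \emph{tuple} of height $\alpha$ is a finite sequence of labeled nodes of height $\alpha$,
called its \emph{entries}.
There is a separate empty tuple $\emptyset_\alpha$ for each $\alpha < \omega_1$.
Comparing tuples of equal length entrywise, we obtain an $\omega_1$-tree $\Tbb$ of all tuples.
The concatenation $x \cat y$ is defined when $x$ and $y$ have the same height.

\begin{defn}
Labeled nodes $(s,i)$ and $(t,j)$ are \emph{adjacent} if $i = j$ and $s \mathrel{G_i} t$.
They are \emph{parallel} if $i = j$ and $s \mathrel{G_{1-i}} t$ fails.
Two tuples, possibly of different heights, are adjacent (parallel) if they have the same length and
their corresponding entries are adjacent (parallel).
We write $x \parallel y$ if $x$ and $y$ are parallel.
\end{defn}

Adjacency passes to extensions, and on labeled nodes it is an open graph.
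The relation $\parallel$ is reflexive and passes to restrictions.
Partition $T$ into countably many $(G_0 \cup G_1)$-cliques, and classify tuples by their length and by
the cliques in which their entries lie.
This partitions $\Tbb$ into countably many \emph{cells} such that
\begin{equation} \label{cells}
\text{parallel tuples of different heights which lie in the same cell are adjacent.}
\end{equation}

\begin{defn}
A \emph{cover} is an uncountable set $W \subseteq \Tbb^{\otimes k}$, for some positive $k \in \omega$,
such that for all $u, v \in W$ there is $i < k$ with $u_i \parallel v_i$.
If all coordinates of all members of $W$ belong to $S \subseteq \Tbb$, then $W$ is a cover \emph{in $S$}.
A set $S \subseteq \Tbb$ is \emph{large} if there is a cover in $S$.
\end{defn}

The downward closure of a cover is a cover, and it has members of every height.
We will need two examples.
The set of empty tuples is large, with $k = 1$.
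Also, because $G_0$ and $G_1$ are disjoint,
\[
W_0 = \{ (\langle (t,0) \rangle, \langle (t,1) \rangle) : t \in T \}
\]
is a cover.

By Zorn's lemma, fix a maximal family $\Jcal$ of downwards closed subsets of $\Tbb$ such that
no finite union of members of $\Jcal$ is large.
By maximality, $\Jcal$ is closed under finite unions, and
\begin{equation} \label{maximal}
\text{if $S \notin \Jcal$ is downwards closed, then $S \cup R$ is large for some $R \in \Jcal$.}
\end{equation}

\begin{lem} \label{plus}
If $R \in \Jcal$, then the set $R^+$ of all tuples $a \cat x \cat b$ with $x \in R$ is in $\Jcal$.
\end{lem}

\begin{proof}
Otherwise, by \eqref{maximal}, there are $R' \in \Jcal$ and a cover $W$ in $R^+ \cup R'$.
For each $w \in W$ and each $i$, choose a block of consecutive entries of $w_i$ which forms a member of
$R \cup R'$.
Passing to an uncountable subset of $W$, we may assume that the positions of the blocks do not depend on $w$.
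Replacing each coordinate by its block gives a cover in $R \cup R'$, which is impossible.
\end{proof}

\begin{lem} \label{independent}
If $S \subseteq \Tbb$ is downwards closed and no two members of $S$ are adjacent, then $S \in \Jcal$.
\end{lem}

\begin{proof}
Otherwise there are $R \in \Jcal$ and a cover $W$ in $S \cup R$.
We may assume that the members of $W$ have distinct heights, and that neither the cell of each $w_i$ nor
the set $I = \{ i : w_i \in R \}$ depends on $w \in W$.
If $u, v \in W$ are distinct and $u_i \parallel v_i$, then $u_i$ and $v_i$ are adjacent by \eqref{cells}.
So they are not both in $S$, and hence $i \in I$.
Thus the projection of $W$ to the coordinates in $I$ is a cover in $R$, which is impossible.
\end{proof}

\section{Positive Tuples} \label{positive section}

We now localize $\Jcal$ to countable models and prove the reflection lemma needed for properness.
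A \emph{model} is a countable $N \prec (H(\omega_2),\in,\Jcal)$ with $T, G_0, G_1 \in N$.
We write $\delta_N = N \cap \omega_1$.
Every tuple of height less than $\delta_N$ belongs to $N$.

\begin{defn}
Let $N$ be a model.
A tuple $y$ is \emph{$N$-positive} if it has height $\delta_N$ and no member of $\Jcal \cap N$ contains
all proper restrictions of $y$.
\end{defn}

\begin{lem} \label{product}
Let $N$ be a model, let $W \in N$ be a downwards closed cover, and let $w \in W$ have height $\delta_N$.
If $y$ is $N$-positive, then $w_i \cat y$ is $N$-positive for some $i$.
\end{lem}

\begin{proof}
Let $W \subseteq \Tbb^{\otimes k}$, and suppose that the conclusion fails.
Taking a finite union, we find $R_1 \in \Jcal \cap N$ which contains all proper restrictions of
$w_i \cat y$ for every $i < k$.
Let
\[
U = \{ x \in \Tbb : \text{for some $w' \in W$, \ $w'_i \cat x \in R_1$ for all $i < k$} \}.
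\]
This set is downwards closed, belongs to $N$, and contains all proper restrictions of $y$.
Hence $U \notin \Jcal$.
By \eqref{maximal}, there are $R_2 \in \Jcal$ and a cover $Z \subseteq \Tbb^{\otimes m}$ in $U \cup R_2$.

Let $R = R_1 \cup R_2^+$, which is in $\Jcal$ by Lemma \ref{plus}.
For each $x \in U \cup R_2$, choose $w^x \in W$ such that $w^x_i \cat x \in R$ for all $i < k$.
If $x \in U$, this is possible by definition, and if $x \in R_2$, any member of $W$ with the height of $x$
will do.
We claim that
\[
\{ ( w^{z_j}_i \cat z_j : i < k, \ j < m ) : z \in Z \}
\]
is a cover.
It is uncountable, as its heights are unbounded.
Given $z, z' \in Z$, first choose $j$ with $z_j \parallel z'_j$, and then choose $i$ with
$w^{z_j}_i \parallel w^{z'_j}_i$.
The two concatenations with index $(i,j)$ are parallel.
This proves the claim, so $R$ is large, which contradicts $R \in \Jcal$.
\end{proof}

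\begin{cor} \label{exist}
For every model $N$, the tuple $\emptyset_{\delta_N}$ and some tuple of length one are $N$-positive.
\end{cor}

\begin{proof}
A set in $N$ which contains $\emptyset_\gamma$ for all $\gamma < \delta_N$ contains all empty tuples by
elementarity, and so is not in $\Jcal$.
Now apply Lemma \ref{product} to $W_0$ and $y = \emptyset_{\delta_N}$.
\end{proof}

\begin{defn}
A set $B \subseteq \Tbb$ is a \emph{bar} if the downwards closed set
\[
S_B = \{ x \in \Tbb : \text{there is no $u \le x$ in $B$} \}
\]
belongs to $\Jcal$.
\end{defn}

\begin{lem} \label{bar}
Let $N$ be a model, let $y$ be $N$-positive, and let $B \in N$ be a subset of $\Tbb$.
\begin{enumerate}[\rm (a)]
\item If $B$ is a bar, then $B$ contains a proper restriction of $y$.
\item If $B$ contains every $u$ such that $u \cat y$ is $N$-positive, then $B$ is a bar.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $S_B \in \Jcal \cap N$.
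For (b), suppose that $S_B \notin \Jcal$.
By \eqref{maximal} and elementarity, there are $R \in \Jcal \cap N$ and a downwards closed cover
$W \in N$ in $S_B \cup R$.
Lemma \ref{product} gives $w \in W$ and $i$ such that $w_i \cat y$ is $N$-positive.
Then $w_i \in B$, so $w_i \notin S_B$, and therefore $w_i \in R$.
But now $R^+ \in \Jcal \cap N$ contains all restrictions of $w_i \cat y$, a contradiction.
\end{proof}

The next lemma iterates Lemma \ref{bar} along a chain of models.
This is the usual reflection argument for side conditions, with bars in place of stationary sets.

\begin{lem} \label{reflect}
Let $M_0 \in \cdots \in M_{n-1}$ be models, where $n \ge 1$, and let $y_i$ be $M_i$-positive for each $i < n$.
Suppose that $E \in M_0$ is a subset of the Cartesian power $\Tbb^{n+1}$ which contains
$(v,u_0,\ldots,u_{n-1})$ whenever $v < y_0$ and each $u_i \cat y_i$ is $M_i$-positive.
Then there is $(v,u_0,\ldots,u_{n-1}) \in E \cap M_0$ such that $v$ is adjacent to $y_0$ and
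$u_i < y_0$ for all $i < n$.
\end{lem}

\begin{proof}
Let $E_n = E$, and for $i < n$ let
\[
E_i = \{ \sigma \in \Tbb^{i+1} : \{ u : (\sigma,u) \in E_{i+1} \} \text{ is a bar} \}.
\]
These sets belong to $M_0$, and hence to every $M_i$.
By downward induction on $i$, the set $E_i$ contains every $\sigma = (v,u_0,\ldots,u_{i-1})$ such that
$v < y_0$ and $u_j \cat y_j$ is $M_j$-positive for all $j < i$.
Indeed, for $i < n$ such a $\sigma$ is in $M_i$, so Lemma \ref{bar}(b) applies to $M_i$, $y_i$, and
$\{ u : (\sigma,u) \in E_{i+1} \}$.
In particular, $E_0$ contains all proper restrictions of $y_0$.

Let $S$ be the set of tuples which have all of their restrictions in $E_0$ and are adjacent to no
member of $E_0$.
Then $S \in \Jcal \cap M_0$ by Lemma \ref{independent}.
So some proper restriction of $y_0$ is not in $S$, and is therefore adjacent to some $v \in E_0$.
By elementarity we may take $v \in M_0$, and $v$ is adjacent to $y_0$ as well.
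Finally, apply Lemma \ref{bar}(a) to $M_0$ and $y_0$ a total of $n$ times, choosing $u_i < y_0$ with
$(v,u_0,\ldots,u_i) \in E_{i+1}$.
\end{proof}

\section{Forcing a Clique} \label{forcing section}

In this section, we define the forcing and prove Theorem \ref{clique}.

\begin{defn} \label{poset}
Let $\p$ consist of all finite functions $p$ whose domain is an $\in$-chain of models, such that:
\begin{enumerate}[(i)]
\item each $p(N)$ is an $N$-positive tuple whose entries are pairwise adjacent;
\item if $N, N' \in \dom(p)$ and $\delta_N < \delta_{N'}$, then every entry of $p(N')$ extends an entry
of $p(N)$.
\end{enumerate}
Let $q \le p$ if $\dom(p) \subseteq \dom(q)$ and, for all $N \in \dom(p)$, every entry of $p(N)$ is an
entry of $q(N)$.
\end{defn}

\begin{lem} \label{proper}
Let $M^* \prec H(\lambda)$ be countable with $T, G_0, G_1, \Jcal \in M^*$, and let $M = M^* \cap H(\omega_2)$.
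Then every $r \in \p$ with $M \in \dom(r)$ is $(M^*,\p)$-generic.
Consequently, $\p$ is proper.
\end{lem}

\begin{proof}
The second assertion follows from the first, since any $p \in \p \cap M^*$ is extended by
$p \cup \{ (M,\emptyset_{\delta_M}) \}$.

Let $D \in M^*$ be dense.
Extending $r$, we may assume that $r \in D$, and we must find $q \in D \cap M^*$ compatible with $r$.
Write
\[
r = r_0 \cup \{ (M_i,y_i) : i < n \}, \qquad \text{where } r_0 \in M = M_0 \in \cdots \in M_{n-1}.
\]
By openness, there is $x < y_0$ whose entries are already pairwise adjacent.
Let $E$ be the set of all $(v,u_0,\ldots,u_{n-1})$ for which there exists a condition in $D$ of the form
\[
q = r_0 \cup \{ (N_i,z_i) : i < n \}, \qquad \text{where } r_0 \in N_0 \in \cdots \in N_{n-1},
\]
such that
\begin{equation} \label{copy}
x \le z_0, \qquad v \le z_0, \qquad \text{and $u_i \cat z_i$ is $N_i$-positive for all $i < n$.}
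\end{equation}
Then $E \in M^* \cap H(\omega_2) = M$, and $r$ witnesses that $E$ satisfies the hypothesis of
Lemma \ref{reflect}.
Take $(v,u_0,\ldots,u_{n-1}) \in E \cap M$ as in the conclusion of that lemma, and a witness $q \in M^*$.
Note that $N_i \in M$ and $u_i = y_0 \res \delta_{N_i}$.
It suffices to show that
\[
s = r \cup \{ (N_i, u_i \cat z_i) : i < n \}
\]
is a condition, for then it extends both $q$ and $r$.

The domain of $s$ is an $\in$-chain and its values are positive.
Requirement (ii) holds because it holds for $q$ and $r$ and $u_0 < \cdots < u_{n-1} < y_0$.
It remains to see that the entries of $u_i \cat z_i$ are pairwise adjacent.
This is true within $z_i$ since $q \in \p$, and within $u_i$ since $x \le u_i$.
An entry of $u_i$ and an entry of $z_i$ extend some entries $u_0(j)$ and $z_0(k)$ respectively,
so we need only check that these are adjacent.
If $j \ne k$, they extend the adjacent entries $x(j)$ and $x(k)$.
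If $j = k$, then $z_0(j)$ extends $v(j)$ and so is adjacent to $y_0(j)$.
By openness, it is adjacent to $y_0(j) \res \delta_{N_0} = u_0(j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clique}]
Take $M^*$ and $M$ as in Lemma \ref{proper}.
By Corollary \ref{exist}, there is a condition of the form $p_0 = \{ (M,\langle (t,i) \rangle) \}$.
We force with $\p$ below $p_0$.
Let $F$ be a generic filter containing $p_0$, and let $Y$ be the set of $s \in T$ such that $(s,i)$
is an entry of a tuple in some member of $F$.
Since $Y \in M^*[F]$, and $t \in Y$ has height $\delta_M = M^*[F] \cap \omega_1$, the set $Y$ is uncountable.
By (i) and (ii), any two incomparable members of $Y$ are $G_i$-related.
As $T$ is a countable union of antichains, $Y$ contains an uncountable $G_i$-clique.
\end{proof}

\section{The Main Result} \label{main section}

To pass from trees to lines, we use three standard facts.

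\begin{fact}[{\cite[Section 5]{trees}}] \label{partition}
Every Aronszajn line $L$ has an Aronszajn partition tree.
That is, there is an Aronszajn tree $T_L$ of nonempty convex subsets of $L$, ordered by reverse inclusion,
in which incomparable nodes are disjoint and each node of limit height is the intersection of its predecessors.
\end{fact}

\begin{fact}[\cite{BMR, ST}] \label{ccc}
Any Aronszajn tree can be made special, that is, a countable union of antichains, by a c.c.c.\ forcing.
The axiom $\textsf{MA}_{\omega_1}$ holds in some c.c.c.\ forcing extension, and it implies that all
Aronszajn trees are special.
\end{fact}

\begin{fact}[{\cite[Theorem 2.1.12]{walks}, \cite{universal}}] \label{minimal}
Under $\textsf{MA}_{\omega_1}$, every Countryman line embeds into each of its uncountable suborders.
\end{fact}

For Fact \ref{minimal} in exactly this form, see \cite[Remark 4.4]{MT}.
We do not use the stronger claim, refuted in \cite{MT} and \cite{polymeris}, that
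$\textsf{MA}_{\omega_1}$ gives a two element basis for the Countryman lines.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T_C$ and $T_A$ as in Fact \ref{partition}, and specialize their disjoint union with a c.c.c.\ forcing.
In the extension, let $T = T_C \otimes T_A$.
Consider nodes $(I,J)$ and $(I',J')$ of $T$ with $I \cap I' = \emptyset$ and $J \cap J' = \emptyset$.
Join them in $G_0$ if the convex sets $I, I'$ lie in the same order as $J, J'$, and join them in $G_1$ otherwise.
These graphs are disjoint.
They are open, because two incomparable nodes of a partition tree first differ at a non-limit level.
If $P \subseteq T_C$ and $Q \subseteq T_A$ are antichains, then $T \cap (P \times Q)$ is a
$(G_0 \cup G_1)$-clique.
So the hypotheses of Theorem \ref{clique} hold.

Use that theorem to add an uncountable $G_i$-clique $\{ (I_\xi,J_\xi) : \xi \in \omega_1 \}$, and choose
$c_\xi \in I_\xi$ and $a_\xi \in J_\xi$.
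The map $c_\xi \mapsto a_\xi$ is strictly increasing if $i = 0$ and strictly decreasing if $i = 1$.
Finally, force $\textsf{MA}_{\omega_1}$ with a c.c.c.\ forcing.
The composition of the three forcings is proper, so $C$ is still uncountable, and hence still Countryman.
By Fact \ref{minimal}, $C$ embeds into $\{ c_\xi : \xi \in \omega_1 \}$.
Therefore $C$ or $C^*$ embeds into $A$.
\end{proof}

\begin{rem}
Theorem \ref{clique} also gives the coloring form of the result, \cite[Theorem 12.1]{KM}, without the
assumption of coherence.
Given a special Aronszajn subtree $T$ of ${}^{<\omega_1} 2$ and a set $K \subseteq T$, join two incomparable
nodes in $G_0$ if their meet is in $K$, and in $G_1$ otherwise.
\end{rem}

\section{The Consistency Strength of Shelah's Conjecture} \label{strength section}

In this section, we prove Theorem \ref{consistency}.
In order to preserve $\omega_2$, we replace chains of models by Todor\v{c}evi\'c's matrices of isomorphic
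models (\cite{directed}; see also \cite{matrices}), and use Shelah's properness isomorphism condition,
the $\omega_2$-p.i.c.

The following property of a forcing $\q$ implies the $\omega_2$-p.i.c.
\begin{itemize}
\item[$(*)$] Suppose that $M^*, K^* \prec H(\lambda)$ are countable and contain $\q$, that
$h : M^* \to K^*$ is an isomorphism fixing $M^* \cap K^*$ pointwise, and that $p \in \q \cap M^*$.
Then some $(M^*,\q)$-generic $q \le p, h(p)$ forces that, for all $r \in \q \cap M^*$, the generic filter
contains $r$ if and only if it contains $h(r)$.
\end{itemize}

\begin{fact}[{\cite[Chapter VIII, Section 2]{proper}}] \label{pic}
Proper forcings of size $\omega_1$ have the $\omega_2$-p.i.c.
Assume \textsf{CH}, and let $( \p_\alpha, \dot \q_\alpha : \alpha \in \omega_2 )$ be a countable support
iteration of proper forcings with the $\omega_2$-p.i.c.
Then $\p_\alpha$ is $\omega_2$-c.c.\ for all $\alpha \le \omega_2$, and forces \textsf{CH} for all
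$\alpha < \omega_2$.
\end{fact}

\begin{lem} \label{matrix}
If $2^{\omega_1} = \omega_2$, then the forcing in Theorem \ref{clique} can be chosen to have size $\omega_2$
and to satisfy $(*)$.
\end{lem}

\begin{proof}
Expand $(H(\omega_2),\in,\Jcal)$ by constants for $T$, $G_0$, $G_1$ and by a bijection
$e : \omega_2 \to H(\omega_2)$.
In this proof, models are countable elementary substructures of the expansion.
If $M$ and $K$ are isomorphic models, then $\delta_M = \delta_K$, and the unique isomorphism
$\pi_{M,K} : M \to K$ fixes $M \cap K$ pointwise.
Indeed, each element of $M \cap K$ is $e(\xi)$ for some $\xi \in M \cap K$.
Both models contain the $e$-least surjection of $\omega_1$ onto $\xi + 1$, so $M \cap \xi = K \cap \xi$
and $\pi_{M,K}(\xi) = \xi$.
In particular, $\pi_{M,K}$ fixes all tuples in $M$, and so $M$ and $K$ have the same positive tuples.
Moreover, if $N \in M$ is a model, then $\pi_{M,K}(N) = \pi_{M,K}[N]$ is a model isomorphic to $N$.
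We call $\delta_N$ the \emph{height} of $N$.

Define $\q$ as in Definition \ref{poset}, replacing the requirement that $\dom(p)$ be an $\in$-chain by
the following, for all $N, N' \in \dom(p)$:
\begin{enumerate}
\item[(iii)] if $\delta_N = \delta_{N'}$, then $N$ and $N'$ are isomorphic and $p(N) = p(N')$;
\item[(iv)] if $\delta_N < \delta_{N'}$, then $N$ belongs to some model in $\dom(p)$ of height $\delta_{N'}$.
\end{enumerate}
As $\q \subseteq H(\omega_2)$, it has size $\omega_2$.

We first check that Lemma \ref{proper} holds for $\q$.
Let $M^*$, $M$, $D$, and $r \in D$ be as in its proof, and let $\mathcal K$ be the set of models in $\dom(r)$
of height $\delta_M$.
By (iv), choose a chain $M = M_0 \in \cdots \in M_{n-1}$ in $\dom(r)$ which represents every height of $r$
from $\delta_M$ on.
Let $y_i = r(M_i)$, choose $x$ as before, and let
\[
b = \{ (\pi_{K,M}(N), r(N)) : K \in \mathcal K, \ N \in K \cap \dom(r) \} \in M.
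\]
Let $E$ be the set of $(v,u_0,\ldots,u_{n-1})$ for which there are $q \in D$ and models
$N_0 \in \cdots \in N_{n-1}$ in $\dom(q)$ such that:
\begin{itemize}
\item $b \in N_0$, and the $N_i$ represent every height of $q$ from $\delta_{N_0}$ on;
\item up to isomorphism of models, the pairs $(N,q(N))$ with $\delta_N < \delta_{N_0}$ are exactly those in $b$;
\item \eqref{copy} holds with $z_i = q(N_i)$.
\end{itemize}
Again $E \in M$, and $r$ witnesses the hypothesis of Lemma \ref{reflect}.
Take $(v,u_0,\ldots,u_{n-1})$ from that lemma and a witness $q \in M^*$.
Let the domain of $s$ consist of $\dom(r)$ and all $\pi_{M,K}(N)$ with $K \in \mathcal K$ and $N \in \dom(q)$.
Let $s$ take the value $u_i \cat z_i$ at height $\delta_{N_i}$, and the value given by $r$ at every other height.
Requirement (iii) is clear, and (i) and (ii) are verified as before.

For (iv), a model $\pi_{M,K}(N)$ belongs to models of all greater heights below $\delta_M$ by (iv) for $q$.
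It also belongs to $K$, and hence to models of all remaining heights.
For a model $N \in \dom(r)$, only the new heights are at issue, so assume that $\delta_N < \delta_M$.
Choose $K \in \mathcal K$ with $N \in K$.
Then $\pi_{K,M}(N) \in N_i$ because $b \in N_i$, and so $N \in \pi_{M,K}(N_i)$.
Thus $s$ is a common extension of $q$ and $r$.
It follows as in Section \ref{forcing section} that $\q$ is proper and adds an uncountable clique below some
condition $p_0$.

Replace $\q$ by its restriction below $p_0$, and let $M^*$, $K^*$, $h$, and $p$ be as in $(*)$.
The expanded structure is the union of the models occurring in $\q$, so it belongs to $M^* \cap K^*$.
Hence $M = M^* \cap H(\omega_2)$ and $K = K^* \cap H(\omega_2)$ are models of the same height $\delta$, and
$h \res M = \pi_{M,K}$.
The condition
\[
q = p \cup h(p) \cup \{ (M,\emptyset_\delta), (K,\emptyset_\delta) \}
\]
is $(M^*,\q)$-generic.
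By symmetry, it is enough to show that if $r \in \q \cap M^*$ and $s \le q, r$, then $s$ is compatible with $h(r)$.

Each $N \in \dom(s)$ of height less than $\delta$ belongs to some $P \in \dom(s)$ of height $\delta$.
Let $\widehat N = \pi_{P,K}(N)$.
This does not depend on $P$, since isomorphisms between models fix their common elements.
It follows that $N \in N'$ implies $\widehat N \in \widehat{N'}$, and that $\widehat N = h(N)$ when $N \in M$.
Also, $\widehat N \in K$.
So adding all pairs $(\widehat N, s(N))$ to $s$ gives a condition which extends $s$ and $h(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{consistency}]
Work in $L$, where \textsf{GCH} holds and there is a Kurepa tree.
Perform a countable support iteration of length $\omega_2$ in which each iterand is either a c.c.c.\ forcing
of size at most $\omega_1$ or a forcing given by Lemma \ref{matrix}.
By Fact \ref{pic} and a count of nice names, each proper initial segment has a dense subset of size at most
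$\omega_2$ and forces \textsf{CH} and $2^{\omega_1} = \omega_2$.
So Lemma \ref{matrix} is available at every stage.
The whole iteration is proper and $\omega_2$-c.c.
Hence the Kurepa tree remains Kurepa, and every subset of $\omega_1$ in the extension appears at an
intermediate stage.

By the usual bookkeeping, we can therefore arrange that the following hold in the extension.
\begin{itemize}
\item $\textsf{MA}_{\omega_1}$.
\item Any two $\omega_1$-dense sets of reals are isomorphic.
Here we use Baumgartner's theorem \cite{reals} that, under \textsf{CH}, two such sets can be made isomorphic
by a c.c.c.\ forcing of size $\omega_1$.
\item Whenever $T$, $G_0$, and $G_1$ are as in Theorem \ref{clique}, one of the two graphs has an
uncountable clique.
\end{itemize}
By the first and third statements and the argument of Section \ref{main section}, every Aronszajn line
contains a copy of $C$ or $C^*$, for any Countryman line $C$.
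By the second, any set of reals of size $\omega_1$ embeds into every uncountable set of reals.
This gives the five element basis.
\end{proof}

\section{Open Problems}

We end with two questions which our method does not settle.
The forcing of Section \ref{forcing section} has size $2^{\omega_1}$, and the model of
Section \ref{strength section} satisfies $2^\omega = \omega_2$.

\begin{question}
Does Shelah's conjecture follow from the forcing axiom for proper forcings of size $\omega_1$?
\end{question}

\begin{question}
Is Shelah's conjecture consistent with $2^\omega > \omega_2$?
\end{question}

\end{document}
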